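\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bP}{\mathbb P}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\wX}{\widetilde X}
\newcommand{\wM}{\widetilde{\mathcal M}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sec}{Sec}

\title{Mori fibre structures on smooth Fano hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pukhlikov proved that the only rationally connected fibrations on a general Fano hypersurface of index two and large dimension are pencils of hyperplane sections, and he conjectured a similar description in higher index. We remove the generality assumption in dimension at least $2^{14}$: on every smooth hypersurface of index two, each fibration with fibres of negative Kodaira dimension is a pencil of hyperplane sections, and there is no other terminal $\bQ$-factorial Fano model of Picard number one. We also show that the conjectured description fails for every smooth hypersurface of index at least three. This determines, in large dimension, the smooth Fano hypersurfaces all of whose Mori fibre structures come from linear projections.
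\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\bP^{n+1}$ be a smooth complex hypersurface of degree $d$, where $n\geq4$ and $2\leq d\leq n+1$. Then $X$ is a Fano variety of Picard number one and \emph{index} $r=n+2-d$. For $1\leq s\leq r-1$, a general linear projection $X\dashrightarrow\bP^s$ has Fano fibres, and resolving it gives a Mori fibre space birational to $X$.

We are concerned with whether these projections, together with $X$ itself, account for all Mori fibre spaces birational to $X$. The problem of finding the degrees for which this holds for every smooth $X$ was posed by de Fernex \cite{dF14}. Pukhlikov conjectured, in the introduction of \cite{Puk16}, that for $d$ at least about $n/2$ the base of a rationally connected fibration on $X$ has dimension at most $r-1$, with equality only for linear projections. The following cases are known.
\begin{itemize}
\item If $r=1$, then every smooth $X$ is birationally superrigid, so it has no other Mori fibre structure. This is the outcome of a long line of work beginning with Iskovskikh and Manin; see \cite{dF13,Kol19}.
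\item If $r=2$, $n\geq16$ and $X$ is \emph{general}, then every rationally connected fibration on $X$ is a pencil of hyperplane sections \cite{Puk16}. The proof imposes regularity conditions on the equation of $X$ at every point, as does its extension to hypersurfaces with quadratic singularities \cite{Puk20}.
\end{itemize}

We treat all smooth hypersurfaces of index two in large dimension. By a \emph{fibration} we mean a dominant rational map $X\dashrightarrow S$, with $\dim S\geq1$, such that $\bC(S)$ is algebraically closed in $\bC(X)$. Two fibrations are identified if they define the same subfield.

\begin{theorem}[Section \ref{sec:two}]\label{thm:two}
Let $X\subset\bP^{n+1}$ be a smooth hypersurface of degree $n\geq2^{14}$.
\begin{enumerate}
\item Every fibration on $X$ whose general fibre has Kodaira dimension $-\infty$ is a pencil of hyperplane sections.
\item Every birational map from $X$ to a terminal $\bQ$-factorial Fano variety of Picard number one is an isomorphism.
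\end{enumerate}
\end{theorem}

In particular, Koll\'ar's question whether smooth hypersurfaces of degree at least five are weakly superrigid \cite[Question 5]{Kol19} has a positive answer for these hypersurfaces.

The proof uses the method of maximal singularities \cite{Puk13}. Given a mobile linear system $\cM$ of degree $e$, one must control the singularities of $(X,\frac2e\cM)$. Centres of large dimension are governed by Pukhlikov's multiplicity bounds. For centres of small dimension we adapt the argument of Zhuang \cite{Zhu20}, which is based on Nadel vanishing and needs no generality. It does, however, need room: away from a small set, the pair must stay klt when its coefficient is increased by a fixed factor. In index one the usual bounds leave a factor of two. In index two they leave nothing, and hyperplane pencils show that they are sharp.

Two new steps overcome this. The first is that the leading term of a divisor along a subvariety can be evaluated on a constant vector, after restricting to a polar hypersurface of $X$. This bounds \emph{infinitely near} multiplicities, and provides the missing room unless $\cM$ is very singular along a linear section of codimension two (Proposition \ref{prop:room}). In the remaining case we blow up that section. The second step is a version of Zhuang's argument over the base of the resulting pencil (Proposition \ref{prop:small}). It applies to all fibres, including those which are cones.

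\subsection{Examples and applications}

Pukhlikov observed that pencils of quadrics give nonlinear Fano fibrations when $r\geq3$, which is why his conjecture describes only those with base of dimension $r-1$. Elementary constructions show that even these need not be linear, and that other Fano models appear as well.

\begin{theorem}[Section \ref{sec:three}]\label{thm:three}
Let $X\subset\bP^{n+1}$ be a smooth hypersurface of degree $d\geq2$ and index $r\geq3$, with $n\geq4$.
\begin{enumerate}
\item $X$ is birational to a smooth Mori fibre space over $\bP^{r-1}$ whose fibration is not a linear projection.
\item $X$ is birational to a singular terminal factorial Fano variety of Picard number one.
\end{enumerate}
\end{theorem}

Thus, in large dimension, Pukhlikov's conjecture holds for every smooth hypersurface of index two and fails for every smooth hypersurface of higher index. Together with the index one case, we obtain a solution of de Fernex's problem in this range.

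\begin{corollary}
Let $X$ be a smooth Fano hypersurface of degree $d\geq2$ and dimension $n\geq2^{14}$. Then every Mori fibre space birational to $X$ is either $X$ itself or induced by a linear projection if and only if $r\leq2$.
\end{corollary}

\begin{remark}
We have not optimized the constant $2^{14}$, and Theorem \ref{thm:two} says nothing about smaller dimensions. For $r\geq3$ our examples contradict the equality case of Pukhlikov's conjecture; we make no claim about the inequality $\dim S\leq r-1$. The fibres in Theorem \ref{thm:three}(1) are still linear sections, and we do not know whether this always holds when $\dim S=r-1$.
\end{remark}

\subsection{Outline}

Section \ref{sec:prelim} collects standard facts about multiplicities. Sections \ref{sec:codim2} and \ref{sec:small} deal with centres of codimension two and of small dimension, respectively. Section \ref{sec:mobile} combines them to describe the singularities of mobile linear systems. The two theorems above are proved in Section \ref{sec:app}.

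\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We work over $\bC$. Until the end of Section \ref{sec:mobile}, $X=\{F=0\}\subset\bP^{n+1}$ is a smooth hypersurface of degree $d$, with
\[
n\geq2^{14},\qquad 2\leq d\leq n.
\]
We write $H$ for the hyperplane class and its pullbacks. A linear system is \emph{mobile} if it has positive dimension and no fixed component.

For a prime divisor $E$ over a normal Gorenstein variety $Y$, let $a(E)=a_Y(E)$ be the discrepancy and $A(E)=a(E)+1$ the log discrepancy. The order of the base ideal of a linear system $\cM$ along $E$ is $\ord_E\cM$. We call the centre of $E$ \emph{small} if its dimension is at most $6$, and \emph{large} otherwise.

We use inversion of adjunction in the following form \cite[Section 9.5]{Laz04}. Let $T$ be a smooth divisor in a smooth variety $V$, and let $\Delta$ be an effective combination of divisors and ideals, none vanishing on $T$. If $(T,\Delta|_T)$ is log canonical at $x$, then so is $(V,T+\Delta)$. In particular, log canonical thresholds do not increase under restriction to smooth subvarieties.

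\subsection{Pencils of hyperplane sections}\label{sec:pencil}

The partial derivatives of $F$ define a finite morphism on $X$. Hence hyperplane sections of $X$ have isolated singularities. A linear section $B=X\cap\{x_0=x_1=0\}$ is therefore singular in dimension at most one, and is integral.

The blowup $\wX$ of $X$ along $B$ is a normal hypersurface in $X\times\bP^1$. Its fibres $X_t$ over $\bP^1$ are the hyperplane sections containing $B$. If $\Phi$ denotes their class, then the exceptional divisor has class $H-\Phi$, and
\[
K_{\wX}\sim-(r-1)H-\Phi.
\]

\begin{lemma}\label{lem:blowup}
\begin{enumerate}
\item At a singular point of $\wX$, its equation in $X\times\bP^1$ has quadratic part of rank at least two.
\item If $E$ has small centre on $Y=X$ or $Y=\wX$, then $A_Y(E)\geq n-7$.
\end{enumerate}
\end{lemma}

\begin{proof}
At any point of $B$, at most one hyperplane of the pencil is tangent to $X$. So at a singular point of $\wX$ the equation can be written as $x_0-\tau x_1$, where $\tau$ is a parameter on $\bP^1$, $x_0$ vanishes to order at least two on $X$, and $x_1$ is a local coordinate on $X$. This gives (1).

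Let $u_1,\dots,u_k$ be regular parameters at the generic point of the centre of $E$ on $X$. Then $k\geq n-6$ and $A_X(E)\geq\sum\ord_Eu_i$. If this centre lies in $B$, we may take $u_1\in I_B$. Since $A_{\wX}(E)=A_X(E)-\ord_EI_B$, part (2) follows.
\end{proof}

\subsection{Multiplicities}

\begin{proposition}\label{prop:mult}
Let $V$ be a smooth projective complete intersection, $Z$ an effective cycle of pure codimension $k$ on $V$, and $S\subset V$ a closed subvariety.
\begin{enumerate}
\item \textup{(\cite[Proposition 5]{Puk02}, \cite[Section 4]{dFEM03})} If $V$ is a hypersurface, $2k<\dim V$ and $\dim S\geq k$, then $\mult_SZ\leq\deg Z/\deg V$.
\item \textup{(\cite[Proposition 2.1]{Suz17})} If $V$ has codimension $c$, $Z$ is rationally equivalent to $mH^k$, and $\dim S\geq kc$, then $\mult_SZ\leq m$.
\end{enumerate}
\end{proposition}

By cutting with a general hyperplane, part (1) also applies on each $X_t$ when $k\leq2$ and $\dim S\geq3$.

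\begin{lemma}\label{lem:bertini}
Let $\mathfrak b$ be a nonzero ideal sheaf on a smooth variety, and $T$ a general member of a base point free linear system. Then $\ord_p(\mathfrak b|_T)=\ord_p\mathfrak b$ for every $p\in T$.
\end{lemma}

\begin{proof}
Choose a stratification by smooth subvarieties along which $\mathfrak b$ has constant order. The initial forms of lowest degree of $\mathfrak b$ at $p$ are invariant under translation by the tangent space of the stratum. By Bertini, $T$ is transverse to all strata, so these forms stay nonzero on its tangent space.
\end{proof}

\subsection{Counting multiplicities}\label{sec:count}

We recall Pukhlikov's technique \cite[Chapter 2, Section 2]{Puk13}. Let $\cM$ be a mobile pencil and $Z$ the intersection cycle of two distinct members. Let $E$ be a divisor whose centre $B_0$ has codimension at least two and meets the smooth locus. Blow up the successive centres $B_0,\dots,B_{K-1}$ of $E$ until $E$ appears.

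For $1\leq i\leq K$, let $p_i$ be the order along $E$ of the $i$th exceptional divisor. Let $\nu_i$ and $m_i$ be the multiplicities along $B_{i-1}$ of the strict transforms of $\cM$ and $Z$. The sequences $p_i$ and $\nu_i$ are nonincreasing, as are the multiplicities of the strict transforms of any effective cycle. One has
\begin{equation}\label{eq:paths}
\ord_E\cM=\sum p_i\nu_i,\qquad a(E)=\sum p_i(\operatorname{codim}B_{i-1}-1),
\end{equation}
and $A(E)\geq p_1\operatorname{codim}B_0$. The first formula also applies to a single divisor.

Let $L$ be the number of centres of codimension at least three, or put $L=1$ if there are none. In both cases $2\sum_{i\leq L}p_i\leq A(E)$. The basic inequality is
\begin{equation}\label{eq:count}
\sum_{i=1}^Kp_i\nu_i^2\leq\sum_{i=1}^Lp_im_i.
\end{equation}
When $B_0$ has codimension two, this follows from Noether's inequality $\sum\nu_i^2\leq m_1$.

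\section{Centres of codimension two}\label{sec:codim2}

The next statement corresponds to the first step in \cite{Puk16}, and its proof uses Pukhlikov's cone construction. We give the argument to make clear that only smoothness of $X$ is needed.

\begin{proposition}\label{prop:linear}
Let $\cM\subset|eH|$ be mobile, and let $B\subset X$ be a subvariety of codimension two with $\nu=\mult_B\cM>e/2$. Then $B$ is a linear section.
\end{proposition}

\begin{proof}
Fix $D\in\cM$. We claim that $\Sec(B)\cap X\subset D$, where $\Sec(B)$ is the secant variety. Near any point of $X$, compose a local equation of $D$ with a local analytic retraction of $\bP^{n+1}$ onto $X$. The resulting function $G$ has order at least $\nu$ at every nearby point of $B$.

Suppose first that $\ell\subset X$ is a limit of lines joining two distinct points of $B$. If $\ell\not\subset D$, counting zeros of $G$ on the approximating lines gives $D\cdot\ell\geq2\nu>e$. Hence $\ell\subset D$.

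Next let $\ell\not\subset X$ join two distinct points of $B$, and choose $v\in\ell\setminus X$. The abstract join of $B$ with itself has dimension $2n-3$, so every component of its fibre over $v$ has positive dimension. We can therefore find a smooth complete curve $C$ and a nonconstant family $P\to C$ of lines through $v$, containing $\ell$, with two distinct sections $\Gamma,\Gamma'$ mapping into $B$. Let $\sigma:P\to\bP^{n+1}$ be the natural map.

Every component of $\sigma^*X$ is disjoint from the section contracted to $v$, and so is numerically a positive multiple of $H$. In particular $\Gamma\equiv\Gamma'\equiv H$. Let $R$ be any other component. Locally $G\circ\sigma$ vanishes along $\nu(\Gamma+\Gamma')$, and on $R$ it is the pullback of an equation of $D$. If $\sigma(R)\not\subset D$, then
\[
e\,H\cdot R\geq\nu(\Gamma+\Gamma')\cdot R=2\nu\,H\cdot R,
\]
which is impossible. Thus $\ell\cap X\subset D$. By continuity the same holds for limits of secant lines not contained in $X$, and the claim follows.

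Since $\cM$ is mobile, $\dim\Sec(B)\leq n-1$. The degree of $B$ is divisible by $d$ by the Lefschetz theorem, so $B$ is not a linear space. The cone over $B$ from a general point $b\in B$ thus has dimension $n-1$, and equals $\Sec(B)$. So the vertex of $\Sec(B)$, which is a linear space, contains $B$ and hence all of $\Sec(B)$. We conclude that $\Sec(B)\cong\bP^{n-1}$ and $B=X\cap\Sec(B)$.
\end{proof}

\section{Centres of small dimension}\label{sec:small}

In this section we consider a linear system $\cM$ on a variety $Y$ and a rational number $\lambda>0$, in one of two settings.
\begin{enumerate}
\item[(a)] $Y=X$, $\cM\subset|eH|$ and $\lambda e<3$. We put $\beta=0$ and $T(E)=0$, and consider all divisors $E$ over $Y$.
\item[(b)] $Y=\wX$, $\cM\subset|\mu H+\nu\Phi|$ and $\lambda\mu<2$. We fix $t\in\bP^1$ and an integer $\beta\geq0$, put $T(E)=\ord_EX_t$, and consider the divisors $E$ whose centre meets $X_t$.
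\end{enumerate}

The idea of bounding the colength of a multiplier ideal by Nadel vanishing, and deducing that its log canonical threshold is large, is due to Zhuang \cite{Zhu20}. In setting (b) we count generators over a discrete valuation ring instead. This makes the bound independent of $\nu$ and $\beta$.

\begin{proposition}\label{prop:small}
Suppose that $\lambda\ord_E\cM<A(E)+\beta T(E)$ whenever $E$ has large centre. Then for every $E$,
\[
\lambda\ord_E\cM<1.001\,A(E)+\beta T(E).
\]
\end{proposition}

\begin{proof}
In case (b), let $R=\cO_{\bP^1,t}$, with uniformizer $\tau$, and replace $Y$ by its base change to $R$. In case (a), let $R=\bC$, and read $\tau^\beta$ as $1$ and $(\tau)$ as the zero ideal. In both cases $Y$ is a complete intersection in $\bP^{n+1}_R$. Write $g(N)$ for the minimal number of generators of a finite $R$-module $N$. It does not increase on passing to submodules or quotients, and it is subadditive in extensions.

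Let $J$ be the multiplier ideal of $\lambda\cM$. It consists of the functions $f$ with $\ord_Ef>\lambda\ord_E\cM-A(E)$ for all $E$. Since $r\geq2$, the bound on $\lambda$ and relative Nadel vanishing \cite[Section 9.4]{Laz04} give
\[
H^q(Y,J(m))=0\qquad(q>0,\ m\geq1).
\]
Put $I=(J:\tau^\beta)$ and $G=\tau^\beta(\cO_Y/J)\cong\cO_Y/I$. By hypothesis, $G$ is supported on finitely many small centres. As $\tau^\beta I\subset J$, it suffices to show that $(Y,I^{1000})$ is log canonical at each closed point $P$, for then $\ord_EI\leq A(E)/1000$.

\emph{Step 1: sections of $G$.} Cut $Y$ successively by seven general hyperplanes, obtaining $Y=Y_0\supset\dots\supset Y_7$. Put $J_i=J\cO_{Y_i}$ and $G_i=\tau^\beta(\cO_{Y_i}/J_i)$, so that $G_7=0$. Each hyperplane avoids the associated points of $\cO_{Y_i}$, $\cO_{Y_i}/J_i$ and $\cO_{Y_i}/(J_i+(\tau^\beta))$. We therefore have exact sequences
\[
0\to J_i(-1)\to J_i\to J_{i+1}\to0,\qquad 0\to G_i(-1)\to G_i\to G_{i+1}\to0.
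\]
The first gives $H^q(J_i(m))=0$ for $q>0$ and $m\geq i+1$. So for $i\leq6$, the module $H^0((\cO_{Y_i}/J_i)(7))$ is generated by the $h=\binom{n+8}{7}$ monomials of degree $7$. Its submodule $H^0(G_i(7))$ then needs at most $h$ generators. The second sequence gives
\[
g(H^0(G(8)))\leq\sum_{i=0}^6g(H^0(G_i(7)))\leq7h.
\]

\emph{Step 2: initial forms of $I$.} Let $V=X$ in case (a) and $V=X\times\bP^1$ in case (b). Let $\fm\subset\cO_{V,P}$ be the maximal ideal and $I'\subset\cO_{V,P}$ the preimage of $I$. Polynomials of degree at most $8$ span $\cO_{V,P}/(I'+(\tau)+\fm^9)$, so this space has dimension at most $7h$ by Step 1. The multiples of $\tau$ span a subspace of $\cO_{V,P}/\fm^9$ of dimension at most $h$. Hence $I'+\fm^9$ has colength at most $8h$.

It follows that the image $U$ of $I'\cap\fm^8$ in $\fm^8/\fm^9$ has codimension at most $8h$. Let $b$ be the dimension of the common zero locus of $U$ in $T_PV$. By Noether normalization,
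\[
\binom{b+7}{8}\leq8\binom{n+8}{7},\qquad\text{so}\qquad b^8\leq64(n+8)^7.
\]
Since $n\geq2^{14}$, we get $b\leq(n+8)/2$, and so $\dim V-b\geq8002$.

\emph{Step 3: the threshold of $I$.} Let $\Lambda\subset V$ be a general smooth germ of dimension $8002$ through $P$. The forms in $U$ have no common zero on $T_P\Lambda\setminus\{0\}$, so the integral closure of $I'|_\Lambda$ contains $\fm_\Lambda^8$. In case (a), the pair $(\Lambda,\fm_\Lambda^{8000})$ is log canonical, and we conclude by inversion of adjunction.

In case (b), cut $\Lambda$ by $8000$ general smooth hypersurfaces through $P$. On the resulting surface, $Y$ cuts out a smooth or nodal curve, by Lemma \ref{lem:blowup}(1). Inversion of adjunction shows that $(\Lambda,Y|_\Lambda+\fm_\Lambda^{8000})$ is log canonical at $P$, and then that $(V,Y+(I')^{1000})$ is. By adjunction, so is $(Y,I^{1000})$.
\end{proof}

\section{Mobile linear systems}\label{sec:mobile}

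Let $\cM\subset|eH|$ be a mobile linear system on $X$. By Proposition \ref{prop:linear}, either $\cM$ has multiplicity at most $e/2$ along every subvariety of codimension two, or it has larger multiplicity along a linear section. We treat the two cases in turn.

\subsection{Low multiplicity in codimension two}

\begin{proposition}\label{prop:room}
Let $\cM\subset|eH|$ be a mobile pencil, spanned by $D_1$ and $D_2$. Suppose that $\mult_YD_1\leq e/2$ for every component $Y$ of $D_1\cap D_2$. Then for every $E$ with large centre,
\[
\tfrac2e\ord_E\cM\leq0.994\,A(E).
\]
\end{proposition}

\begin{proof}
Let $\fa$ be the base ideal of $\cM$, and let $S$ be a subvariety of dimension $7$ of the base locus. It is enough to find a point of $S$ at which $\fa$ has log canonical threshold at least $2/(0.994\,e)$. Write
\[
Z=D_1\cdot D_2=\sum z_YY,\qquad \nu_Y=\mult_YD_1,
\]
and let $f$ be an equation of $D_1$.

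\emph{Step 1: a polar cycle.} Let $v\in\bC^{n+2}$ be general, and put $X_v=X\cap\{\partial_vF=0\}$. This is a smooth complete intersection of codimension two. Regard $f$ as a function on the punctured affine cone $\widehat X$. Its derivatives of order less than $\nu_Y$ vanish on the cone $\widehat Y$. Those of order $\nu_Y$ therefore define a nonzero section $d^{\nu_Y}f$ of $\operatorname{Sym}^{\nu_Y}\Omega_{\widehat X}|_{\widehat Y}$.

The constant vector $v$ is tangent to $\widehat X$ at the points over $X_v$. So
\[
\delta_Y=d^{\nu_Y}f(v,\dots,v)
\]
is a section of $\cO(e-\nu_Y)$ on the reduced scheme $Y\cap X_v$. Locally it is the restriction of the result of applying to $f$ a differential operator on $X$ of order at most $\nu_Y$.

The variety of pairs $(y,v)$ with $y\in\widehat Y$ and $v\in T_y\widehat X$ is irreducible, and $d^{\nu_Y}f(v,\dots,v)$ does not vanish identically on it. Hence, for general $v$, the section $\delta_Y$ is nonzero on every component of $Y\cap X_v$. We obtain an effective $\bQ$-cycle
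\[
\Theta=\sum_Y\frac{z_Y}{e-\nu_Y}\operatorname{div}(\delta_Y)
\]
on $X_v$, rationally equivalent to $e^2H^3$.

Let $x$ be a general point of a component of $S\cap X_v$, which has dimension $6$. Proposition \ref{prop:mult}(2) gives
\begin{equation}\label{eq:polar}
\mult_x(Z\cdot X_v)\leq e^2,\qquad \mult_x\Theta\leq e^2.
\end{equation}
Let $T\subset X_v$ be a general linear section of dimension three through $x$, viewed as a germ at $x$. The multiplicities in \eqref{eq:polar} are unchanged by restriction to $T$.

By inversion of adjunction, it suffices to bound the threshold of $\fa|_T$ at $x$. For this we need only consider divisors $E$ over $T$ with centre $x$. Fix such an $E$, and use the notation of Section \ref{sec:count} for $\cM|_T$. Then $m_i\leq m_1\leq e^2$ for all $i$.

\emph{Step 2: if $L\geq2$ and $\nu_2>4e/5$, then $m_2\leq5e^2/6$.} Here $B_1$ is a point $p$ on the blowup $T^+$ of $T$ at $x$. Near $x$, let $X^+$ be the blowup of $X$ along $S$, and let $u$ be an equation of its exceptional divisor at $p\in T^+\subset X^+$.

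We may construct $T^+$ from $X^+$ by cutting with general members of base point free systems: first the polar hypersurface, then six hyperplanes, which isolate the point $x$ of $S$, and finally strict transforms of hyperplanes through $x$. So $\nu_1=\mult_S\cM$, and by Lemma \ref{lem:bertini} the weak transform of $\fa$ on $X^+$ has order $\nu_2$ at $p$. In particular,
\[
f\in u^{\nu_1}\fm_p^{\nu_2}\subset\cO_{X^+,p}.
\]

A vector field on $X$ lifts to $u^{-1}\eta$, where $\eta$ is regular and $\eta(u)\in(u)$. It therefore maps $u^a\fm_p^b$ into $u^{a-1}\fm_p^{b-1}$. Thus $\delta_Y$ is the restriction of a function on $X$ whose pullback lies in $u^{\nu_1-\nu_Y}\fm_p^{\nu_2-\nu_Y}$.

Let $m_1(Y)$ and $m_2(Y)$ be the multiplicities of the curve $Y\cdot T$ at $x$ and of its strict transform at $p$. Intersecting this curve with the above function gives
\[
\mult_x\operatorname{div}(\delta_Y)\geq(\nu_1-\nu_Y)m_1(Y)+(\nu_2-\nu_Y)m_2(Y).
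\]
Since $\nu_1\geq\nu_2>4e/5$ and $\nu_Y\leq e/2$, both ratios $(\nu_i-\nu_Y)/(e-\nu_Y)$ are at least $3/5$. Summing over $Y$ and using \eqref{eq:polar}, we find $\frac35(m_1+m_2)\leq e^2$. As $m_2\leq m_1$, the claim follows.

\emph{Step 3: the estimate.} Put
\[
\theta_i=\nu_i/e,\qquad Q=\sum_{2\leq i\leq L}p_i,\qquad Q'=\sum_{i>L}p_i.
\]
Then $A(E)\geq2p_1+2Q+Q'$ and $A(E)\geq3p_1$.

Suppose first that $L=1$ or $\theta_2>4/5$. By \eqref{eq:count} and Step 2, $\sum p_i\theta_i^2\leq p_1+\frac56Q$. The inequality $2\theta\leq0.98+\theta^2/0.98$ gives
\[
2\sum p_i\theta_i\leq0.98\,(p_1+Q+Q')+\frac{p_1+\frac56Q}{0.98}.
\]
Otherwise $2\theta_i-\theta_i^2\leq0.96$ for $i\geq2$. Also $2\theta_1-\theta_1^2\leq1$, and $\sum p_i\theta_i^2\leq p_1+Q$ by \eqref{eq:count}. Therefore
\[
2\sum p_i\theta_i\leq2p_1+1.96\,Q+0.96\,Q'.
\]
In both cases,
\[
\tfrac2e\ord_E(\cM|_T)\leq0.98\,(2p_1+2Q+Q')+0.042\,p_1\leq0.994\,A(E).\qedhere
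\]
\end{proof}

\begin{theorem}\label{thm:canonical}
Let $\cM\subset|eH|$ be mobile, with $\mult_B\cM\leq e/2$ for every linear section $B$ of codimension two. Then $(X,\frac2e\cM)$ is canonical.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:linear}, the same bound holds for every subvariety of codimension two. Passing to the system spanned by sums of two members doubles $e$ and all orders, so we may assume $e\geq2$. A general member of $\cM$ is smooth off the base locus, and hence a general pencil in $\cM$ satisfies the hypothesis of Proposition \ref{prop:room}. We replace $\cM$ by such a pencil, and show that $\frac2e\ord_E\cM\leq a(E)$ for every exceptional $E$.

If the centre of $E$ has codimension two, then every $\nu_i\leq e/2$, and \eqref{eq:paths} gives the result. If the centre is large and has codimension at least three, then $m_i\leq e^2$ by Proposition \ref{prop:mult}(1). By \eqref{eq:count},
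\[
\tfrac2e\sum p_i\nu_i\leq\sum p_i(1+\nu_i^2/e^2)\leq\sum p_i+\sum_{i\leq L}p_i\leq a(E).
\]

Finally, take $\lambda=2.01/e$. Since $1.005\cdot0.994<1$, Proposition \ref{prop:room} shows that Proposition \ref{prop:small} applies. If the centre of $E$ is small, then $A(E)\geq n-7$, and so
\[
\tfrac2e\ord_E\cM<\tfrac{1.001}{1.005}A(E)\leq A(E)-1.\qedhere
\]
\end{proof}

\subsection{High multiplicity along a linear section}

Now suppose that $\nu=\mult_B\cM>e/2$ for a linear section $B$ of codimension two. We use the notation of Section \ref{sec:pencil}. The strict transform $\wM$ of $\cM$ on $\wX$ has class $\mu H+\nu\Phi$, where $\mu=e-\nu\geq0$. If $\mu=0$, its members are unions of fibres. If $\mu>0$, we put $\kappa=\nu/\mu>1$.

\begin{theorem}\label{thm:vertical}
Suppose that $\mu>0$. There are integers $\beta_t\geq0$, for $t\in\bP^1$, such that $\sum\beta_t<\kappa-1$ and
\begin{equation}\label{eq:vertical}
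\tfrac1\mu\ord_E\wM\leq a_{\wX}(E)+\sum_t\beta_t\ord_EX_t
\end{equation}
for every $E$ over $\wX$.
\end{theorem}

\begin{proof}
We may replace $\wM$ by a general pencil in it. Following Pukhlikov's approach to Fano fibrations \cite{Puk13}, write the intersection cycle of two members as
\[
Z=Z^h+\sum_tZ_t,
\]
where $Z_t$ is supported on $X_t$ and all components of $Z^h$ dominate $\bP^1$. Define $v_t$ by $\deg Z_t=v_t\mu^2d$. Since $H$ is nef and $Z\equiv\mu^2H^2+2\mu\nu H\Phi$, we have
\[
\sum v_t\leq2\kappa+1,\qquad \deg(Z^h\cdot X_t)=\mu^2d.
\]

Set $\beta_t=0$ if $v_t\leq6$, and $\beta_t=\lceil(v_t-6)/6\rceil<v_t/6$ otherwise. If some $v_t$ exceeds $6$, then $\kappa>5/2$, and so
\[
\sum\beta_t<(2\kappa+1)/6<\kappa-1.
\]
If none does, then $\sum\beta_t=0<\kappa-1$. It remains to prove \eqref{eq:vertical}, which is clear unless $E$ is exceptional.

Suppose that $E$ has large centre $S$. Choose $t$ such that $X_t$ meets $S$, and put $T(E)=\ord_EX_t$. We apply Proposition \ref{prop:mult}(1) on $X_t$, along a component of $S\cap X_t$, which has dimension at least $6$. Multiplicities do not decrease under proper intersection with $X_t$, so
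\[
\mult_S\wM\leq\mu,\qquad \mult_SZ^h\leq\mu^2,\qquad \mult_SZ_t\leq v_t\mu^2.
\]
The first bound and \eqref{eq:paths} give $\frac1\mu\ord_E\wM\leq a(E)$, which proves \eqref{eq:vertical} for $E$.

To deal with small centres we need two further estimates for this $E$. If $S\subset X_t$, the restriction of a general member of $\wM$ to $X_t$ has multiplicity at most $\mu$ along $S$. Inversion of adjunction then gives
\begin{equation}\label{eq:first}
\tfrac1\mu\ord_E\wM\leq A(E)-T(E).
\end{equation}
This also holds if $S\not\subset X_t$, since then $T(E)=0$.

Next, $Z_t$ contributes to $m_i$ only if $B_{i-1}$ lies on the strict transform of $X_t$, and the corresponding $p_i$ sum to at most $T(E)$. No other vertical cycle contains $S$. Hence \eqref{eq:count} gives
\[
\sum p_i\nu_i^2\leq\mu^2\left(\tfrac12A(E)+v_tT(E)\right).
\]
Using $2\nu_i/\mu\leq1+\nu_i^2/\mu^2$ and $\sum p_i\leq A(E)$, we obtain
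\begin{equation}\label{eq:second}
\tfrac1\mu\ord_E\wM\leq\tfrac34A(E)+\tfrac12v_tT(E).
\end{equation}
Averaging \eqref{eq:first} and \eqref{eq:second} with weights $3/4$ and $1/4$ yields
\[
\tfrac1\mu\ord_E\wM\leq\tfrac{15}{16}A(E)+\tfrac{v_t-6}{8}T(E).
\]

Take $\lambda=21/(20\mu)$. Since $\frac{21}{20}\cdot\frac{15}{16}<1$ and $\frac{21}{160}(v_t-6)\leq\beta_t$, the hypothesis of Proposition \ref{prop:small} holds for every $t$, with $\beta=\beta_t$. So if $E$ has small centre meeting $X_t$, then
\[
\tfrac1\mu\ord_E\wM<\tfrac{20}{21}\bigl(1.001\,A(E)+\beta_tT(E)\bigr)\leq A(E)-1+\beta_tT(E),
\]
by Lemma \ref{lem:blowup}(2).
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Hypersurfaces of index two}\label{sec:two}

Let $d=n\geq2^{14}$, and let $\cM\subset|eH|$ be mobile. Choose a resolution $p:W\to X$ on which the strict transform of $\cM$ is base point free, with class $M_W$. If $\cM$ has multiplicity greater than $e/2$ along a linear section $B$ of codimension two, we also let $W$ dominate $\wX$.

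\begin{corollary}\label{cor:cases}
One of the following holds.
\begin{enumerate}
\item $K_W+\frac2eM_W$ is $\bQ$-linearly equivalent to an effective $p$-exceptional divisor.
\item For some rational $c>0$, the divisor $K_W+cM_W$ has Iitaka dimension one.
\item $\cM$ is composed with a pencil of hyperplane sections.
\end{enumerate}
\end{corollary}

\begin{proof}
In the situation of Theorem \ref{thm:canonical}, part (1) holds because $K_X\sim-2H$. Otherwise either $\mu=0$, which gives (3), or Theorem \ref{thm:vertical} applies. In that case $K_{\wX}+\frac1\mu\wM\sim_{\bQ}(\kappa-1)\Phi$, so $K_W+\frac1\mu M_W$ has Iitaka dimension at most one. By \eqref{eq:vertical}, it is $\bQ$-linearly equivalent to the sum of $(\kappa-1-\sum\beta_t)\Phi$ and an effective divisor. This gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
For (1), take the base $S$ to be projective, and let $\cM$ be the pullback of a very ample system on $S$. Then $M_W$ is trivial on a general fibre of $W\to S$. In the first two cases of Corollary \ref{cor:cases}, that fibre would have a nonzero pluricanonical form. So the third case holds, and $\bC(S)\subset\bC(x_0/x_1)$ for some linear forms $x_0,x_1$. This extension is algebraic, and therefore trivial.

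For (2), let $\chi:X\dashrightarrow Y$ be the given map, and let $\cM$ be the transform of a very ample system $|-mK_Y|$. We obtain a morphism $q:W\to Y$. For every rational $c$,
\[
K_W+cM_W\sim_{\bQ}(cm-1)q^*(-K_Y)+E_Y,
\]
where $E_Y$ is effective and its support is the union of all $q$-exceptional divisors. The Iitaka dimension is $-\infty$, $0$ or $n$, according as $cm<1$, $cm=1$ or $cm>1$. This excludes the second case of Corollary \ref{cor:cases}, and the third is excluded because $\chi$ is birational.

In the first case the Iitaka dimension is zero at $c=2/e$. So $2m/e=1$, and $E_Y$ is $p$-exceptional. Both $X$ and $Y$ are $\bQ$-factorial of Picard number one, so $p$ and $q$ contract the same number of divisors. Hence $\chi$ is an isomorphism in codimension one. It identifies the anticanonical rings of $X$ and $Y$, and is therefore an isomorphism.
\end{proof}

\subsection{Hypersurfaces of index at least three}\label{sec:three}

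\begin{proof}[Proof of Theorem \ref{thm:three}]
For (1), put $s=r-1\geq2$. Choose general bilinear forms $b_1,\dots,b_s$, and let
\[
X'=\{(x,y)\in X\times\bP^s : b_1(x,y)=\dots=b_s(x,y)=0\}.
\]
By the theorems of Bertini and Lefschetz, $X'$ is smooth and connected, of dimension $n$ and Picard number two. A general $x\in X$ determines $y$ uniquely, so $X'\to X$ is birational. By adjunction, $-K_{X'}$ is the restriction of $\cO(1,1)$. Hence $X'\to\bP^s$ is a Mori fibre space.

Its general fibre is a smooth hypersurface of degree $d$ in the linear space $L_y=\{b_1(\cdot,y)=\dots=b_s(\cdot,y)=0\}$, and so spans $L_y$. If the fibration were a linear projection, two general spaces $L_y$ and $L_{y'}$ would meet in its centre, which has codimension $s+1$. But $L_y\cap L_{y'}$ is cut out by $2s$ general linear forms, so its codimension is $\min(2s,n+2)\geq s+2$. Here the empty set has codimension $n+2$.

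For (2), choose general coordinates $x_0,\dots,x_{n+1}$ and a general quadratic form $q(x)$. If $F$ is the equation of $X$, let
\[
Y=\{F(x)=0,\ x_0z=q(x)\}\subset\bP^{n+2}.
\]
Let $o\in Y$ be the point $x=0$. Projection from $o$ identifies $Y\setminus\{o\}$ with an open subset of the blowup of $X$ along the smooth subvariety $\{x_0=q=0\}$. So $Y$ is birational to $X$, and is smooth away from $o$.

Near $o$, set $z=1$. The second equation expresses $x_0$ as a function of order at least two in $x_1,\dots,x_{n+1}$. Thus $o$ is a hypersurface singularity of multiplicity $d$, whose projectivized tangent cone is the smooth hyperplane section $X\cap\{x_0=0\}$. Blowing up $o$ resolves it, with discrepancy $n-d=r-2>0$, so $Y$ is terminal.

Since $n\geq4$, Grothendieck's theorems show that $Y$ is factorial, with Picard group generated by $\cO_Y(1)$. Finally, $-K_Y\sim(r-1)H$ is ample.
\end{proof}

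\end{document}
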